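# The truncation property and extinction at criticality for all long-range contact processes on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the contact process on $\mathbb Z^d$, $d\ge1$, with arbitrary translation-invariant infection rates. For summable rates, we prove that a surviving process still survives after truncation at a finite range, that the critical process dies out, and that the survival probability is continuous in all parameters. No symmetry, irreducibility, decay rate or tail regularity is assumed. We also prove that the critical recovery rate is at least an absolute constant times the total infection rate. This settles the truncation question for all non-summable rates as well. Truncation and extinction at criticality extend to a large class of groups.

## 1. Introduction

A *kernel* is a function $\lambda:\mathbb Z^d\to[0,\infty)$ vanishing at the origin $o$. Write $\lambda(H)=\sum_{y\in H}\lambda(y)$ and $|\lambda|=\lambda(\mathbb Z^d)$. Let $\ell^1_+$ be the set of summable kernels, with the $\ell^1$ metric.

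In the contact process with kernel $\lambda\in\ell^1_+$ and recovery rate $\delta>0$, an infected site $x$ recovers at rate $\delta$ and infects $x+y$ at rate $\lambda(y)$. Let $\phi(\lambda,\delta)$ be the probability that the process started from $\{o\}$ survives forever, and set
$$\delta_c(\lambda)=\inf\{\delta>0:\phi(\lambda,\delta)=0\},\qquad \lambda_k(y)=\lambda(y)\mathbf 1\{\|y\|\le k\}.$$
The kernel has the *truncation property*, or is *resilient*, if $\phi(\lambda,\delta)>0$ implies $\phi(\lambda_k,\delta)>0$ for some $k$.

### Previous results

Bezuidenhout and Grimmett [7] proved that the critical nearest-neighbour process dies out. Bezuidenhout and Gray [6] extended this to finite-range kernels. Grimmett and Hiemer [11, §7] sketched an extension to long-range oriented percolation under a tail regularity condition.

For summable kernels of infinite range, the best results we know are those of Bethuelsen and Namugera [5]. They prove resilience in two cases:

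- $\lambda$ is invariant under permutations and sign changes of the coordinates, and $\lambda(y)\asymp\|y\|^{-\alpha}$ with $\alpha>d$;
- $\lambda(y)=O(\|y\|^{-\alpha})$ with $\alpha>2d+1$.

They note that the power law in the first case can be relaxed to $\lambda\{\|y\|>rL\}\le c\,\lambda\{\|y\|>L\}$, for some $r>1>c$ and all large $L$. The second case relies on at most linear spread of the infection. For resilient kernels they deduce extinction at criticality, and continuity of $\phi$ and $\delta_c$ along sequences with $\sum_y\sup_{m\ge n}|\lambda^{(m)}(y)-\lambda(y)|\to0$.

When $|\lambda|=\infty$, the truncation question asks whether for every $\delta$ some $\lambda_k$ survives. Van Enter, de Lima and Valesin [10] proved this for symmetric kernels supported on the coordinate axes, with $d\ge2$. Alves, Hilário, de Lima and Valesin [2] proved it when $\limsup_{\|y\|\to\infty}\lambda(y)>0$. See [8] for related results on oriented percolation.

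For *unoriented* percolation, the non-summable problem was recently solved by Hartarsky, Severo and Teixeira [12]. The summable problem and continuity of the phase transition are treated under symmetry and tail assumptions in [4, 17]. These results do not cover the contact process.

### New results

**Theorem 1.** *Let $d\ge1$.*

(a) *For every $\lambda\in\ell^1_+$ and $\delta>0$, $\phi(\lambda_k,\delta)\uparrow\phi(\lambda,\delta)$. In particular, every summable kernel is resilient.*

(b) *For every nonzero $\lambda\in\ell^1_+$, $\phi(\lambda,\delta_c(\lambda))=0$.*

(c) *The function $\phi$ is continuous on $\ell^1_+\times(0,\infty)$, and $\delta_c$ is continuous on $\ell^1_+$.*

New cases include the one-sided kernels $y^{-\alpha}\mathbf 1\{y>0\}$ on $\mathbb Z$ with $1<\alpha<3$, and kernels with slowly varying tails such as $\|y\|^{-d}\log^{-2}(1+\|y\|)$.

**Theorem 2.** *For every $\beta>0$ there is $C(\beta)<\infty$, independent of $d$ and $\lambda$, such that*
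$$C(\beta)\,\delta\le|\lambda|<\infty\quad\Longrightarrow\quad\phi(\lambda,\delta)\ge1-\beta .$$
*Consequently, in every dimension $d\ge1$:*

(a) *$c|\lambda|\le\delta_c(\lambda)\le|\lambda|$ for all $\lambda\in\ell^1_+$, where $c>0$ is an absolute constant;*

(b) *if $|\lambda|=\infty$, then $\phi(\lambda_k,\delta)\to1$ for every $\delta>0$.*

We derive Theorem 1 from a statement about a countable group $G$, on which $x$ infects $xg$ at rate $\lambda(g)$.

**Theorem 3.** *Let $\lambda$ be a summable kernel on $G$. Suppose that some homomorphism $\pi:G\to\mathbb R$ does not vanish identically on the support of $\lambda$. If summable kernels $\lambda^{(n)}$ converge pointwise to $\lambda$ and $\delta_n\to\delta>0$, then*
$$\liminf_{n\to\infty}\phi(\lambda^{(n)},\delta_n)\ge\phi(\lambda,\delta).$$

This gives truncation and extinction at criticality on, for example, infinite finitely generated nilpotent groups, free groups and all products $\mathbb Z\times H$, whenever the support of $\lambda$ generates the group. Some hypothesis is needed. On the hierarchical group there are surviving contact processes [3], but every finitely supported kernel confines the infection to a finite subgroup.

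### Method

A block construction needs error probabilities that are small in terms of the *shape* of the blocks. With an irregular kernel, the infection may leave a region by jumps spread over arbitrarily many length scales, so the shape is not controlled. The hypotheses of [5] exclude this behaviour.

Our main new step is a volume-doubling argument (Proposition 10). Suppose that the infection confined to a space-time strip emits many long jumps, but few at any single dyadic scale. Jumps at well-separated scales land in disjoint strips, where they start independent copies of the process. If the infected space-time volume is $V$, this doubles it while using kernel mass only of order $1/V$, up to a logarithmic factor. These costs are summable over repeated doublings, and this forces a single scale to receive many jumps. At that scale we obtain blocks of a universal shape.

Seeds, steering and the use of Harris' inequality come from [7]. Tilting the strips and controlling only one spatial direction come from [6]. Measuring a cluster by its expected number of outgoing arrows comes from [11, 5]. Defining good blocks through conditional probabilities, as in Section 3, resembles a device of Kozma and Nitzan [13]. A sum over dyadic volumes also appears, in a different argument, in [12].

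## 2. Preliminaries

In Sections 2–6, $G$ is a countable group with identity $o$, $\pi:G\to\mathbb R$ is a homomorphism, $\lambda$ is a summable kernel, and $\delta>0$.

**Graphical representation** (see [15]). On each line $\{x\}\times(0,\infty)$ place independent Poisson processes of *marks*: recovery marks at rate $\delta$ and, for each $g$, arrows with *label* $g$ at rate $\lambda(g)$. An arrow located at $(x,t)$ has *tail* $(x,t)$ and *head* $(xg,t)$. Heads arrive at each site at rate $|\lambda|$. The law of the marks is invariant under left multiplication and time shifts. Almost surely no two marks occur at the same time. Let $(\mathcal F_t)$ be the completed natural filtration.

A *path* is a right-continuous function $\sigma:[s,t]\to G$, $s\le t$, with finitely many jumps, each along an arrow, and with no recovery mark at $(\sigma(r),r)$ for $s<r\le t$. It lies *inside* a space-time set $D$ if the closure of its graph is contained in $D$.

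For space-time sets $X,Y$, we write "$X\to Y$ inside $D$" if **every** point of $Y$ is the endpoint of a path inside $D$ that starts in $X$. For $z=(x,t)$ and $A\subset G$, put
$$t(z)=t,\qquad zA=xA\times\{t\},\qquad A_0=A\times\{0\}.$$

For finite $B\subset G$, the contact process is $\xi^B_t=\{y:B_0\to(y,t)\}$. The number of sites it visits by time $t$ is dominated by a Yule process of rate $|\lambda|$.

We use the strong Markov property, the compensation formula for Poisson processes, and Harris' inequality [14, Theorem 20.4]. Call an event *increasing* if it is preserved by adding arrows and deleting recovery marks. Harris' inequality says that increasing events are positively correlated, and hence so are decreasing events.

Let $q(B)$ be the probability that $\xi^B$ dies out, and let $q_0=q(\{o\})>0$. Harris' inequality and Lévy's zero–one law give
$$q(B\cup\{y\})\ge q_0\,q(B),\tag{1}$$
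$$q(\xi^B_t)\longrightarrow\mathbf 1\{\xi^B\text{ dies out}\}\quad\text{a.s.}\tag{2}$$

**Seeds.** Let $A\ni o$ be finite. A point $(x,t)$ is *fertile* if
$$(x,t)\to xA\times\{t+1\}\quad\text{inside }xA\times[t,t+1].$$
This event depends only on marks in $xA\times(t,t+1]$. Its probability $\gamma=\gamma(A)$ does not depend on $(x,t)$. We call $A$ a *seed* if $\gamma>0$, and we put $\rho=\max_{a\in A}|\pi(a)|$.

**Lemma 4.** *If $\phi(\lambda,\delta)>0$, there are seeds $A$ with $q(A)$ arbitrarily small.*

*Proof.* By (2), there are finite sets $B$ with $q(B)$ arbitrarily small and $\mathbb P(\xi^{\{o\}}_t=B)>0$ for some $t$. Write each element of $B$ as a product of elements of the support of $\lambda$. Let $A\supset B$ consist of $o$ and all initial subproducts of these products. For each $a\in A$, with positive probability $(o,0)\to(a,1)$ inside $A\times[0,1]$. By Harris' inequality $A$ is a seed, and $q(A)\le q(B)$. ∎

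**Strips.** For $v\in\mathbb R$ and $L>0$, set
$$h_v(x,t)=\pi(x)-vt,\qquad S(v,L)=\{z\in G\times[0,\infty):|h_v(z)|<L\}.$$
Strips are open. The process obtained by using only paths inside a strip is therefore right-continuous and piecewise constant.

## 3. A block condition

Let $M=640$ and let $A\ni o$ be finite. We say that $\mathrm{BC}(A,\varepsilon)$ holds if there are $v\in\mathbb R$ and $\ell,T>0$ for which each of the following three events has probability greater than $1-\varepsilon$. Each event asks for a point $z$ with $t(z)\le4T$ and $A_0\to zA$ inside $S(v,M\ell)$. In addition, they require respectively
$$(\uparrow)\ \ t(z)\ge T,\qquad(+)\ \ h_v(z)\ge\ell,\qquad(-)\ \ h_v(z)\le-\ell .$$

**Lemma 5.** *Suppose $\mathrm{BC}(A,\varepsilon)$ holds for $(\lambda,\delta)$. If summable kernels $\lambda^{(n)}$ converge pointwise to $\lambda$ and $\delta_n\to\delta$, then it holds for $(\lambda^{(n)},\delta_n)$ for all large $n$.*

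*Proof.* Each event is witnessed by finitely many paths. Hence there is a finite $\Lambda\subset G$ such that the three probabilities still exceed $1-\varepsilon$ when only paths in $\Lambda$ are allowed. The restricted events depend on finitely many Poisson processes on $[0,4T]$. Their joint law is continuous in total variation as a function of the rates. ∎

**Proposition 6.** *For every $\beta>0$ there is $\varepsilon(\beta)>0$, depending on nothing else, such that $\mathrm{BC}(A,\varepsilon(\beta))$ implies $q(A)\le\beta$.*

*Proof.* Assume $\mathrm{BC}(A,\varepsilon)$ with $\theta:=\sqrt{10(M+2)\varepsilon}<1$. Rescale time so that $T=1$, and put $u=h_v/\ell$. For $i\in\mathbb Z$ and $n\ge0$, define
$$C_i=\{|u-i|<3M+1\},\qquad D_{i,n}=\{|u-i|\le2M,\ 10n\le t\le10n+4\}.$$

*Step 1: steering.* Let $z\in D_{i,n}$ and $j=i\pm1$. We claim that, with probability at least $1-\theta^2$, we have $zA\to z'A$ inside $C_j$ for some $z'\in D_{j,n+1}$.

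Start at $w=z$. At the current point $w$, try the translate by $w$ of the event $(+)$ if $u(w)<j-M$, of $(-)$ if $u(w)>j+M$, and of $(\uparrow)$ otherwise. If the event occurs, move to its earliest witnessing point, breaking ties by an enumeration of $G$. The earliest time exists by right-continuity and is a stopping time. Each attempt therefore fails with conditional probability at most $\varepsilon$. Stop once $t(w)\ge10(n+1)$.

A move changes $u$ by less than $M$ and $t$ by at most $4$. A sideways move decreases $|u-j|$ by at least $1$. Initially $|u-j|\le2M+1$, so after every move $|u-j|\le2M$. Thus all paths used lie inside $C_j$, and the final point lies in $D_{j,n+1}$.

There are at most $M+1$ consecutive sideways moves, and the procedure has stopped once ten upward moves have been made. So there are at most $10(M+2)$ attempts, which proves the claim.

*Step 2: good sets.* For finite $B\subset G$, let $F_{i,n}(B)$ be the event that $B\times\{10n\}\to zA$ inside $C_i$ for some $z\in D_{i,n}$. Call $B$ *$(i,n)$-good* if $\mathbb P(F_{i,n}(B))\ge1-\theta$. Good sets are nonempty, and finite supersets of good sets are good. The block condition forces $\rho<2M\ell$, so $A_0\subset C_0$ and $A$ is $(0,0)$-good.

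Let $B$ be $(i,n)$-good and put
$$B'=\{y:\ B\times\{10n\}\to(y,10n+10)\text{ inside }C_{i-1}\cup C_{i+1}\}.$$
Apply Step 1 at the earliest witness of $F_{i,n}(B)$. Since $C_i\subset C_{i-1}\cup C_{i+1}$, the resulting paths pass through $B'$ at time $10n+10$. Hence, for $j=i\pm1$,
$$\mathbb P\big(F_{i,n}(B)\setminus F_{j,n+1}(B')\big)\le\theta^2 .$$
Both $F_{i,n}(B)$ and $B'$ are $\mathcal F_{10n+10}$-measurable. If $B'$ is not $(j,n+1)$-good, then $F_{j,n+1}(B')$ fails with conditional probability greater than $\theta$. Therefore
$$\mathbb P\big(F_{i,n}(B),\ B'\text{ is not }(j,n+1)\text{-good}\big)\le\theta .$$
Let $\Gamma_{i,n}(B)$ be the event that $B'$ is $(j,n+1)$-good for both $j=i\pm1$. It has probability at least $1-3\theta$. It depends only on marks in $C_{i-1}\cup C_{i+1}$ with times in $(10n,10n+10]$.

*Step 3: comparison.* Declare $(i,n)$ *open* if either $\xi^A_{10n}$ is not $(i,n)$-good, or it is and $\Gamma_{i,n}(\xi^A_{10n})$ occurs. The rows before row $n$ are $\mathcal F_{10n}$-measurable. Given $\mathcal F_{10n}$, row $n$ is $(6M+4)$-dependent, and each of its sites is open with probability at least $1-3\theta$.

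By [16], such a row dominates an i.i.d. Bernoulli family of density $p(\theta)$, where $p(\theta)\to1$ as $\theta\to0$. Applying this row by row, the whole field dominates an i.i.d. field of that density.

Suppose there is an infinite open path $(i_n,n)_{n\ge0}$ with $i_0=0$ and $|i_{n+1}-i_n|=1$. By induction $\xi^A_{10n}$ is $(i_n,n)$-good for all $n$, so $\xi^A$ survives. In independent oriented site percolation, the probability of such a path tends to $1$ as $p\to1$ [9, §10]. This proves the proposition. ∎

## 4. The process in a strip

Fix a seed $A$. Call $(v,L)$ *wide* if $L>10(\rho+|v|)$. For a wide pair, define
$$I=\{z:A_0\to z\text{ inside }S(v,L)\},\qquad\zeta_t=\{x:(x,t)\in I\},$$
$$\tau=\inf\{t:\zeta_t=\emptyset\},\qquad W=\int_0^\infty|\zeta_t|\,dt .$$
We write $I(v,L)$ and $W(v,L)$ when necessary, and call $W$ the *volume*. All these objects increase with $L$. Also $\tau\le W$, and almost surely $W<\infty$ if and only if $\tau<\infty$.

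For $r>0$, let $E^\pm_r=E^\pm_r(v,L)$ be the increasing event that there are $w\in I$ and $z$ with
$$\pm h_v(z)>rL,\qquad t(z)<t(w)+3,\qquad w\to zA\text{ inside }S(v,300L).$$

Call a wide pair *$\eta$-admissible* if there is $T_0\ge4$ with
$$(1-\gamma)^{T_0/2-1}\le\eta,\qquad\mathbb P(\tau\le T_0)\le\eta .$$
This property is preserved when $L$ or $\eta$ increases.

### 4.1. From strips to blocks

**Lemma 7.** *Let $0<\eta<1$ and let $(v,L)$ be $\eta$-admissible. Suppose that either*

(a) *both $E^+_{1/2}$ and $E^-_{1/2}$ have probability at least $1-\eta$, or*

(b) *one of $E^+_{90}$ and $E^-_{90}$ has probability at least $1-\eta$.*

*Then $\mathrm{BC}(A,2\sqrt\eta)$ holds.*

*Proof.* For each event $E$ assumed to have probability at least $1-\eta$, let $E[T]$ be the same event with the extra requirement $t(w)\le T$. We first find $T\ge T_0$ such that, for each such $E$,
$$\mathbb P(\tau<T)\le\sqrt\eta,\qquad\mathbb P(E[T]^c)\le\sqrt\eta.\tag{3}$$
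If $\mathbb P(\tau\le t)<\sqrt\eta$ for all $t$, any large $T$ works, because $E[T]\uparrow E$. Otherwise let $T$ be the least $t$ with $\mathbb P(\tau\le t)\ge\sqrt\eta$. Then $T>T_0$ and the first inequality holds. Since $E[T]^c\cap\{\tau\le T\}\subset E^c$, Harris' inequality gives
$$\mathbb P(E[T]^c)\,\mathbb P(\tau\le T)\le\eta,$$
and the second inequality follows.

On $\{\tau\ge T\}$, test one point of $I$ for fertility at each integer time in $[T/2,T)$. There are at least $T/2-1$ such times. Hence, outside an event of probability at most $\sqrt\eta+\eta<2\sqrt\eta$, there is $z$ with
$$T/2\le t(z)\le2T,\qquad A_0\to zA\text{ inside }S(v,2L).\tag{4}$$
The points $z$ supplied by $E[T]$ also satisfy $t(z)\le2T$.

We check the block condition with time scale $T/2$ and $\ell=L/2$, so that $M\ell=320L$. In case (a), it follows from (3) and (4) with the same $v$.

In case (b), suppose the sign is $+$; the other sign is symmetric. Use the tilt $v'=v+10L/T$. Up to time $2T$ we have $|h_{v'}-h_v|\le20L$, so all the paths involved lie inside $S(v',320L)$. A point supplied by $E^+_{90}[T]$ has $h_{v'}>70L$ and witnesses $(+)$. A point satisfying (4) has $h_{v'}<2L-5L$ and witnesses both $(\uparrow)$ and $(-)$. ∎

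### 4.2. Exits

An *exit* is a point $(y,t)\notin S(v,L)$ of one of two kinds:

- an *arrow exit* is the head of an arrow whose tail is in $I$;
- a *drift exit* satisfies $y\in\zeta_{t-}$ and $|h_v(y,t)|=L$.

Each site has at most one drift exit, at a deterministic time. Almost surely no mark occurs at any of these countably many times.

An arrow whose label satisfies $|\pi(g)|\ge2L$ cannot have both ends in the strip, so $I$ is independent of all such arrows. This gives the following fact, with the convention $\infty\cdot0=0$.

**(P)** *If $H\subset\{|\pi|\ge2L\}$, then given $I$, the number of arrow exits with label in $H$ is Poisson with mean $W\lambda(H)$. These numbers are conditionally independent for disjoint sets $H$.*

An exit $(y,t)$ is *productive* if $(y,t)\to yA\times\{t'\}$ inside $yA\times[t,t']$ for some $t'\in[t,t+2]$. Along these paths, $h_v$ differs from $h_v(y,t)$ by at most $\rho+2|v|<L/2$. Every exit is reached from a point of $I$ just before time $t$. Hence:

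**(E)** *If $r\ge1$ and there is a productive exit with $rL\le\pm h_v\le201L$, then $E^\pm_{r-1/2}$ occurs.*

**Lemma 8.** *For every $\kappa>0$ there is $m_0=m_0(A,\lambda,\delta,\kappa)$ with the following property. Let $(v,L)$ be wide and $H\subset G$. Let $\mathcal X$ be the set of arrow exits with label in $H$, or the union of this set with the set of drift exits. Then*
$$\mathbb P(|\mathcal X|\ge m_0,\ \text{no exit in }\mathcal X\text{ is productive})\le\kappa .$$

*Proof.* Let $\mathcal N$ be the event that no exit in $\mathcal X$ is productive. Let $U_s$ be the set of sites $y$ for which there is $(y,t)\in\mathcal X$ with $t<s\le t+1$ and no recovery mark at $y$ during $(t,s)$. The process $(U_s)$ is adapted and left-continuous, and its values are finite sets. Put $O_t=\int_0^t|U_s|\,ds$.

*Bounding $O_\infty$ on $\mathcal N$.* A finite set $B$ contains at least $|B|/|A|^2$ points $y$ whose translates $yA$ are disjoint. So, with $c=\gamma/|A|^2$, the probability that no point of $B\times\{s\}$ is fertile is at most $e^{-c|B|}$. For fixed $a\in[0,1)$, it follows that
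$$\prod_{k=0}^{n-1}e^{c|U_{a+k}|}\,\mathbf 1\{\text{no point of }U_{a+k}\times\{a+k\}\text{ is fertile}\}$$
is a supermartingale with respect to $(\mathcal F_{a+n})_{n\ge0}$.

Almost surely no mark occurs at the times $a+k$, and then all the indicators equal $1$ on $\mathcal N$. Thus $c\,\mathbb E\big[\sum_k|U_{a+k}|;\mathcal N\big]\le1$. Integrating over $a$ gives
$$\mathbb E[O_\infty;\mathcal N]\le1/c.\tag{5}$$

*Bounding $|\mathcal X|$.* Let $Y$ count the recovery marks and arrow heads $(y,s)$ with $y\in U_s$. For $(y,t)\in\mathcal X$, let $t^+$ be the first time after $t$ of a recovery mark or an arrow head at $y$. If $t^+\le t+1$, then $(y,t^+)$ is counted by $Y$. Otherwise the segment $\{y\}\times(t,t+1]$ contributes $1$ to $O_\infty$. For distinct exits of the same kind, the segments $\{y\}\times(t,t^+]$ are disjoint. Therefore
$$|\mathcal X|\le2(O_\infty+Y).$$
For $R>0$, apply the compensation formula to the predictable integrand $\mathbf 1\{y\in U_s,\ O_s\le R\}$. It gives
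$$\mathbb E[Y;O_\infty\le R]\le(\delta+|\lambda|)\,\mathbb E\int_0^\infty|U_s|\mathbf 1\{O_s\le R\}\,ds\le(\delta+|\lambda|)R .$$
Together with (5) and Markov's inequality, this yields
$$\mathbb P(\mathcal N,\ |\mathcal X|\ge m_0)\le\frac1{cR}+\frac{2(1+\delta+|\lambda|)R}{m_0}.$$
Choose $R$ large, and then $m_0$. ∎

**Lemma 9.** *Let $N$ be the total number of exits. For all $s,m>0$,*
$$\mathbb P(\tau<\infty,\ N\le m)\le\mathbb E\big[1\wedge q_0^{-m}q(\zeta_s)\big].$$

*Proof.* Let $N_t$ count the exits up to time $t$, and put $Q_t=q_0^{N_t}q(\zeta_t)\in[0,1]$. Write $B=\zeta_{t-}$. The process $Q$ changes only in the following ways.

- At a recovery mark at $x\in B$, it changes by $q_0^{N_{t-}}[q(B\setminus\{x\})-q(B)]$.
- At an arrow from $x\in B$ to $y$, it changes by at most $q_0^{N_{t-}}[q(B\cup\{y\})-q(B)]$. This is an equality if the head is in the strip, and follows from (1) otherwise.
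- At drift exits it does not increase, again by (1).

Conditioning on the first mark of the unrestricted process shows that
$$\sum_{x\in B}\Big(\delta[q(B\setminus\{x\})-q(B)]+\sum_g\lambda(g)[q(B\cup\{xg\})-q(B)]\Big)=0 .$$
Since $\mathbb E\int_0^t|\zeta_r|\,dr<\infty$, the compensation formula shows that $Q$ is a supermartingale. On $\{\tau<\infty,N\le m\}$ its limit is at least $q_0^m$. The conditional probability of this event given $\mathcal F_s$ is therefore at most $q_0^{-m}Q_s\le q_0^{-m}q(\zeta_s)$. ∎

## 5. Volume doubling

Define the tail mass and the mass of one dyadic scale by
$$\bar\mu(L)=\lambda\{g:|\pi(g)|\ge100L\},\qquad\mu(L)=\lambda\{g:100L\le|\pi(g)|<200L\}.$$

**Proposition 10.** *Let $K>0$ and $0<\eta<1/4$. There is $K'$, depending only on $K$, $\eta$ and $\gamma$, with the following property. Suppose that $(v,L)$ is wide and*
$$\mathbb P\big(W(v,L)\,\bar\mu(L)\ge K'\big)\ge1-\eta .$$
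*Then there is $L'\ge L$ with*
$$\mathbb P\big(W(v,L')\,\mu(L')\ge K\big)\ge1-2\eta .$$

*Proof.* For $k\ge0$ put
$$a_k=\frac{4(1+K)}{\gamma}\log\frac{2^{k+1}}\eta,\qquad b_k=a_k+8K,$$
and let $K'=1+\sum_{k\ge0}2^{-k}b_k<\infty$. The hypothesis implies $\bar\mu(L)>0$. Set
$$L_j=2^jL,\qquad\mu_j=\mu(L_j),\qquad V_k=2^kK'/\bar\mu(L).$$
Then $V_0\sum_{j\ge0}\mu_j=K'$.

Suppose the conclusion fails. We construct integers $0=j_0<j_1<\cdots$ such that
$$\mathbb P\big(W(v,L_{j_k})\ge V_k\big)\ge1-(2-2^{-k})\eta,\tag{6}$$
$$V_0\sum_{0\le j<j_k}\mu_j\le\sum_{0\le l<k}2^{-l}b_l.\tag{7}$$
Letting $k\to\infty$ in (7) then gives $K'\le K'-1$, a contradiction.

Both statements hold for $k=0$. Assume them for $k$, and write $i=j_k$.

*Choice of $j_{k+1}$.* Since $W$ increases with the width and the conclusion fails, (6) implies
$$V_k\mu_j<K\qquad\text{for all }j\ge i.\tag{8}$$
By (7) and the definition of $K'$, we have $V_k\sum_{j\ge i}\mu_j>b_k>a_k$. Let $n\ge i$ be minimal with $V_k\sum_{j=i}^n\mu_j\ge a_k$, and set $j_{k+1}=n+8$. Minimality and (8) give
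$$V_k\sum_{j=i}^{n+7}\mu_j\le a_k+8K=b_k .$$
This proves (7) for $k+1$.

*Independent trials.* Let $J$ consist of the even integers or of the odd integers in $[i,n]$, chosen so that $V_k\sum_{j\in J}\mu_j\ge a_k/2$. The regions
$$R_j=\{97L_j<|h_v|<203L_j\},\qquad j\in J,$$
are disjoint from each other and from $S(v,L_i)$. They all lie in $S(v,L_{n+8})$.

Write $I=I(v,L_i)$ and $W=W(v,L_i)$. For $j\in J$, let $z_j=(x_j,t_j)$ be the first arrow exit whose label satisfies $100L_j\le|\pi(g)|<200L_j$, if there is one. Then $99L_j<|h_v(z_j)|<201L_j$. By (P), given $I$, the events "$z_j$ exists" are independent. On $\{W\ge V_k\}$, their conditional probabilities are at least
$$1-e^{-V_k\mu_j}\ge\frac{V_k\mu_j}{1+K},$$
by (8) and the inequality $1-e^{-x}\ge x/(1+x)$.

Put $z_j'=(x_j,t_j+1)$. Say that trial $j$ *succeeds* if:

- $z_j$ exists and is fertile; and
- the process started from $z'_jA$ and restricted to $\{|h_v-h_v(z_j')|<L_i\}$ has volume at least $V_k$.

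The set $I$ and all the points $z_j$ are determined by the marks located in $S(v,L_i)$. Given these marks, trial $j$ depends only on marks in $\{|h_v-h_v(z_j)|<2L_i\}\subset R_j$. The trials are therefore conditionally independent. By translation invariance and (6), each trial for which $z_j$ exists succeeds with conditional probability at least $\gamma(1-2\eta)\ge\gamma/2$. Hence
$$\mathbb P(W\ge V_k,\ \text{no trial succeeds})\le\prod_{j\in J}\Big(1-\frac{\gamma V_k\mu_j}{2(1+K)}\Big)\le\exp\Big(-\frac{\gamma a_k}{4(1+K)}\Big)=2^{-k-1}\eta .$$

If $W\ge V_k$ and trial $j$ succeeds, then $I(v,L_{n+8})$ has volume at least $V_k$ in each of the disjoint sets $S(v,L_i)$ and $R_j$. Thus $W(v,L_{j_{k+1}})\ge V_{k+1}$. This proves (6) for $k+1$. ∎

## 6. Survival implies the block condition

**Proposition 11.** *Suppose that $\phi(\lambda,\delta)>0$, and that $\lambda(g_*)>0$ and $\pi(g_*)\ne0$ for some $g_*\in G$. Then for every $\varepsilon>0$ there is a seed $A$ satisfying $\mathrm{BC}(A,\varepsilon)$.*

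*Proof.* Fix $\eta\in(0,1/4)$ with $4\sqrt\eta\le\varepsilon$, and put $\kappa=\eta^3/10$. It suffices to verify the hypotheses of Lemma 7 with $4\eta$ in place of $\eta$. Make the following choices in order.

1. By Lemma 4, choose a seed $A$ with $q(A)<\kappa$.
2. Take $m_0$ from Lemma 8. Choose $K$ with $\mathbb P(\mathrm{Poisson}(K/2)<m_0)\le\eta$, and take $K'$ from Proposition 10. Put $m=\max(m_0,K'/\kappa)$.
3. Choose $s\ge20$ such that
$$(1-\gamma)^{s/2-1}\le\eta,\qquad\mathbb E\big[1\wedge q_0^{-2m}q(\xi^A_s)\big]<\kappa .$$
This is possible because, by (2), the expectation tends to $q(A)$ as $s\to\infty$.
4. Let $\Omega_L$ be the event that every site visited by $\xi^A$ up to time $3s+3$ has $|\pi|<L/2$. Choose $L>\max(20\rho,|\pi(g_*)|)$ with $\mathbb P(\Omega_L)\ge1-\kappa$.

Put $v_0=L/(2s)$ and consider $|v|\le v_0$. The pair $(v,L)$ is wide. On $\Omega_L$ we have $\zeta_t=\xi^A_t$ for all $t\le s$. Hence $\mathbb P(\tau\le s)\le2\kappa$, so $(v,L)$ is $\eta$-admissible. Lemma 9 also gives
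$$\mathbb P(\tau<\infty,\ N\le2m)\le2\kappa.\tag{9}$$
Define the increasing event
$$E^0(v)=\{W(v,L)\ge K'/\bar\mu(L)\},$$
where $K'/0=\infty$.

**Case 1: $\mathbb P(E^0(v))\ge1-\eta$ for some $|v|\le v_0$.**

Suppose first that $\bar\mu(L)>0$, and take $L'\ge L$ from Proposition 10. For one choice of sign, the set
$$H=\{g:100L'\le\pm\pi(g)<200L'\}\tag{10}$$
has $\lambda(H)\ge\mu(L')/2$. By (P), with probability at least $1-3\eta$ there are at least $m_0$ exits from $S(v,L')$ with label in $H$. By Lemma 8, with probability at least $1-4\eta$ there is a productive one. Such exits satisfy $99L'\le\pm h_v\le201L'$. By (E),
$$\mathbb P(E^\pm_{90}(v,L'))\ge1-4\eta,$$
and Lemma 7(b) applies.

Suppose now that $\bar\mu(L)=0$. Then $\mathbb P(\tau=\infty)\ge1-\eta$. Choose an integer $k$ with $100L\le k|\pi(g_*)|<101L$. For a point $(x,n)$, consider the event that $(x,n)\to(xg_*^k,n+1)$ through the sites $x,xg_*,\dots,xg_*^k$, and that the endpoint is fertile. This event has a fixed positive probability and depends only on marks with times in $(n,n+2]$.

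Test it at one point of $I$ at each even time. Almost surely on $\{\tau=\infty\}$, some test succeeds. Then $E^\pm_{90}(v,L)$ occurs, with the sign of $\pi(g_*)$. Again Lemma 7(b) applies.

**Case 2: $\mathbb P(E^0(v)^c)>\eta$ for all $|v|\le v_0$.**

Call an exit *long* if it is an arrow exit whose label has $|\pi(g)|\ge100L$, and *short* otherwise. Short exits satisfy $L\le|h_v|\le101L$.

Suppose that none of $E^0(v)$, $E^+_{1/2}(v,L)$ and $E^-_{1/2}(v,L)$ occurs. Then $\tau\le W<\infty$, and by (E) no short exit is productive. So one of the following events occurs.

- There are at least $m$ short exits and none is productive. By Lemma 8, this has probability at most $\kappa$.
- $E^0(v)$ fails and there are at least $m$ long exits. By (P) and Markov's inequality, this has probability at most $K'/m\le\kappa$.
- $\tau<\infty$ and $N\le2m$. By (9), this has probability at most $2\kappa$.

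Put $f^\pm(v)=\mathbb P(E^\pm_{1/2}(v,L)^c)$. Harris' inequality gives $\eta f^+(v)f^-(v)\le4\kappa$, so $f^+(v)f^-(v)<\eta^2$. The two sets
$$\mathcal V^\pm=\{v\in[-v_0,v_0]:f^\pm(v)<\eta\}$$
therefore cover $[-v_0,v_0]$.

*Both sets are relatively open.* Fix the marks. An occurrence of $E^\pm_{1/2}(v,L)$ is witnessed by finitely many paths, whose closed graphs are compact, and all the constraints involving $v$ are strict. The same paths witness the event for all $v'$ near $v$. By Fatou's lemma, $f^\pm$ is upper semicontinuous.

*Both sets are nonempty.* Take $v=v_0$. On $\Omega_L$, every site $x$ infected at time $3s$ has $h_v(x,3s)<L/2-3L/2=-L$, so $\tau\le3s$. A point $z$ witnessing $E^+_{1/2}$ would then be infected before time $3s+3$, and would have $h_v(z)<L/2$. This is impossible. Hence $f^+(v_0)\ge1-\kappa>\eta$, and so $v_0\in\mathcal V^-$. Symmetrically, $-v_0\in\mathcal V^+$.

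Since $[-v_0,v_0]$ is connected, some $v$ lies in $\mathcal V^+\cap\mathcal V^-$. Lemma 7(a) applies to this $v$. ∎

## 7. Proofs of the theorems

### Proof of Theorem 3

We may assume $\phi:=\phi(\lambda,\delta)>0$. Fix $\beta\in(0,\phi)$. Proposition 11 gives a seed $A$ satisfying $\mathrm{BC}(A,\varepsilon(\beta))$. By Lemma 5 and Proposition 6, for large $n$ the $(\lambda^{(n)},\delta_n)$-process started from $A$ survives with probability at least $1-\beta$.

Under $(\lambda,\delta)$, almost surely on survival from $o$, some infected point at an integer time is fertile. So there are a finite $\Lambda\subset G$ and an integer $R$ such that the event
$$\{(o,0)\to xA\times\{k\}\text{ inside }\Lambda\times[0,R]\text{ for some }x\in G\text{ and some integer }k\}$$
has probability greater than $\phi-\beta$. As in Lemma 5, the same bound holds under $(\lambda^{(n)},\delta_n)$ for large $n$. The Markov property at the first such $k$ gives
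$$\phi(\lambda^{(n)},\delta_n)\ge(\phi-\beta)(1-\beta).$$
Let $n\to\infty$ and then $\beta\to0$. ∎

### Proof of Theorem 2

Let $\pi:\mathbb Z^d\to\mathbb R$ be an injective homomorphism, given by a linear form with rationally independent coefficients. Choose $\eta\in(0,1/4)$, depending only on $\beta$, with $2\sqrt{3\eta}\le\varepsilon(\beta)$. By rescaling time, we may assume $\delta=\eta/4$.

Take $A=\{o\}$ and $v=0$, so that $\rho=0$ and $\gamma=e^{-\delta}$. With probability at least $1-\eta$ there is no recovery mark at $o$ during $[0,4]$. Hence, for every $L>0$, the pair $(0,L)$ is $\eta$-admissible with $T_0=4$, and
$$\mathbb P(W(0,L)\ge4)\ge1-\eta .$$

Let $K=2\log(1/\eta)$ and take $K'$ from Proposition 10. This number depends only on $\beta$. Suppose that $|\lambda|\ge K'$. Since $\pi$ is injective, $\bar\mu(L)\ge|\lambda|/4$ for small $L>0$. Proposition 10 then gives $L'$ with
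$$\mathbb P\big(W(0,L')\mu(L')\ge K\big)\ge1-2\eta .$$

Choose $H$ as in (10), with $\lambda(H)\ge\mu(L')/2$. By (P), an exit with label in $H$ exists with probability at least $1-2\eta-e^{-K/2}=1-3\eta$. When $A=\{o\}$, every exit is productive, by taking $t'=t$. So (E) and Lemma 7(b) give $\mathrm{BC}(\{o\},2\sqrt{3\eta})$. Proposition 6 now yields $\phi(\lambda,\delta)\ge1-\beta$. This proves the first assertion, with $C(\beta)=4K'/\eta$.

The lower bound in (a) follows with $c=1/C(1/2)$. The upper bound follows from the branching estimate $\mathbb E|\xi^{\{o\}}_t|\le e^{(|\lambda|-\delta)t}$. Part (b) follows because $|\lambda_k|\to\infty$. ∎

### Proof of Theorem 1

With $\pi$ injective, Theorem 3 applies to every nonzero $\lambda\in\ell^1_+$. Its conclusion is trivial for $\lambda=0$.

(a) Apply Theorem 3 to the sequence $(\lambda_k)$, and use monotonicity.

(b) By Theorem 2, $0<\delta_c(\lambda)<\infty$. Apply Theorem 3 with $\lambda^{(n)}=\lambda$ and $\delta_n=\delta_c(\lambda)+1/n$.

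(c) Theorem 3 shows that $\phi$ is lower semicontinuous. For the other direction, write $\xi_t=\xi_t^{\{o\}}$ and couple the processes with parameters $(\lambda,\delta)$ and $(\lambda',\delta')$ by sharing as many marks as possible. While they agree, they separate at rate at most $\Delta|\xi_t|$, where $\Delta=\|\lambda-\lambda'\|_1+|\delta-\delta'|$. They therefore separate by time $t$ with probability at most $\Delta te^{|\lambda|t}$. So $\mathbb P(\xi_t\ne\emptyset)$ is continuous in the parameters. Its infimum over $t$ is $\phi$, which is thus upper semicontinuous.

Finally, let $\lambda^{(n)}\to\lambda$ in $\ell^1$. If $0<\delta<\delta_c(\lambda)$, then $\phi(\lambda^{(n)},\delta)>0$ for large $n$. Hence $\liminf\delta_c(\lambda^{(n)})\ge\delta_c(\lambda)$.

If $\delta>\delta_c(\lambda)$, the sharpness theorem for summable kernels ([18, Theorem 1]; see also [1]) says that $\mathbb E|\xi_t|$ decays exponentially. Fix $t$ with $\mathbb E|\xi_t|<1$. The coupling above, with uniform integrability from the Yule bound, shows that this inequality also holds for $(\lambda^{(n)},\delta)$ when $n$ is large. Additivity gives $\mathbb E|\xi_{kt}|\le(\mathbb E|\xi_t|)^k$, so these processes die out. Hence $\limsup\delta_c(\lambda^{(n)})\le\delta_c(\lambda)$. ∎

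## References

1. M. Aizenman and P. Jung, *On the critical behavior at the lower phase transition of the contact process*, ALEA 3 (2007), 301–320.
2. C. Alves, M. Hilário, B. N. B. de Lima and D. Valesin, *A note on truncated long-range percolation with heavy tails on oriented graphs*, J. Stat. Phys. 169 (2017); arXiv:1709.09757.
3. S. R. Athreya and J. M. Swart, *Survival of contact processes on the hierarchical group*, Probab. Theory Related Fields 147 (2010); arXiv:0808.3732.
4. J. Bäumler, *Continuity of the critical value and a shape theorem for long-range percolation*, arXiv:2312.04099.
5. S. A. Bethuelsen and F. Namugera, *The truncation property and continuity for the long-range contact process on $\mathbb Z^d$*, arXiv:2604.15753.
6. C. Bezuidenhout and L. Gray, *Critical attractive spin systems*, Ann. Probab. 22 (1994), 1160–1194.
7. C. Bezuidenhout and G. Grimmett, *The critical contact process dies out*, Ann. Probab. 18 (1990), 1462–1482.
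8. A. M. Campos and B. N. B. de Lima, *Truncation of long-range percolation models with square non-summable interactions*, arXiv:2009.13671.
9. R. Durrett, *Oriented percolation in two dimensions*, Ann. Probab. 12 (1984), 999–1040.
10. A. C. D. van Enter, B. N. B. de Lima and D. Valesin, *Truncated long-range percolation on oriented graphs*, J. Stat. Phys. 164 (2016); arXiv:1509.02042.
11. G. Grimmett and P. Hiemer, *Directed percolation and random walk*, in *In and Out of Equilibrium*, Birkhäuser, 2002.
12. I. Hartarsky, F. Severo and A. Teixeira, *Weighted isoperimetry implies percolation*, arXiv:2609.07768.
13. G. Kozma and S. Nitzan, *A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality*, arXiv:2401.12397.
14. G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.
15. T. M. Liggett, *Stochastic Interacting Systems: Contact, Voter and Exclusion Processes*, Springer, 1999.
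16. T. M. Liggett, R. H. Schonmann and A. M. Stacey, *Domination by product measures*, Ann. Probab. 25 (1997), 71–95.
17. Y. R. Pei, *No infinite cluster at criticality for long-range percolation with fast-decaying interactions*, arXiv:2611.01490.
18. J. M. Swart, *A simple proof of exponential decay of subcritical contact processes*, Probab. Theory Related Fields 170 (2018), 1–9.
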